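\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,times}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\BB}{\mathcal B}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\begin{document}

\title{The Giroux correspondence via the transverse Markov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Breen--Honda--Huang that any two strongly Weinstein open books of a closed contact manifold, of any dimension, are strongly stably equivalent. The two open books are joined by a chain of pencils. Each pencil has a transverse link in $S^3$ as its discriminant, and positive Markov moves of this link lift to positive stabilizations. No convex hypersurface theory is used.
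\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Giroux \cite{Gi02} described contact manifolds in terms of open books with Weinstein pages. The harder half of his correspondence says that the open book is unique up to positive stabilization. In arbitrary dimensions this was proved by Breen, Honda and Huang \cite{BHH}, using the convex hypersurface theory of \cite{BCHH}. Here we deduce it from a theorem about braids in the $3$-sphere.

\subsection{Main result}

We use the terminology of \cite{BHH}. Let $(M^{2n+1},\xi)$, $n\ge1$, be a closed cooriented contact manifold. An {\em OBD} of $(M,\xi)$ is an open book decomposition with contact binding whose pages are positively transverse to some Reeb field, and hence are Liouville. A Liouville domain is {\em $1$-Weinstein} if its Liouville field is gradient-like for a function with only Morse and birth-death critical points. It is {\em $2$-Weinstein} if swallowtails are allowed too.

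\begin{defn}
An OBD is {\em strongly Weinstein} if every page is $1$-Weinstein. A {\em strong homotopy} is a path of OBDs in which every page is $2$-Weinstein.
\end{defn}

\begin{defn}
Let an OBD have page $W$ and monodromy $\mu$, and let $L_0\subset W$ be a regular Lagrangian disk with Legendrian boundary. Attach a Weinstein $n$-handle $h$ along $\p L_0$, and let $L$ be the union of $L_0$ and the core of $h$. The OBD $(W\cup h,\mu\circ\tau_L)$, where $\tau_L$ is the positive Dehn twist, is a {\em (positive) stabilization}. Two strongly Weinstein OBDs are {\em strongly stably equivalent} if one can pass between them by stabilizations, their inverses, conjugations and strong homotopies.
\end{defn}

\begin{theorem}[Stabilization equivalence]\label{thm:main}
Any two strongly Weinstein OBDs of $(M,\xi)$ are strongly stably equivalent.
\end{theorem}

\begin{remark}
A stabilization must also be given a loop of Weinstein pages. We only need the simplest kind. The disk $L_0$ is the cocore of a handle, and the new loop is the old one with $h$ attached and with one turn of the Milnor fibration of a node inserted near $L$. During that turn the two critical points on $L$ trade places.
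\end{remark}

\subsection{Relation to earlier work}

The proof in \cite{BHH} needs the plug construction of \cite{BCHH} in two parameters, a Kirby calculus for bypasses, a case-by-case study of codimension-two bifurcations, and separate arguments for isotopies and births of handles. Licata and V\'ertesi \cite{LV} give a proof by convex surfaces in dimension three. None of this enters below, and all dimensions are treated together. Besides textbook material, we quote three results: the transverse Markov theorem \cite{OS}, the symplectic Picard--Lefschetz theorem \cite{Se}, and the Lov\'asz local lemma \cite{EL}.

Our methods are closest to those of Giroux and Mohsen. They obtained open books from Donaldson's sections \cite{Do,IMP,Mo} and announced that these particular open books are stably equivalent \cite{Gi02}. We do not use their results. The main new point is that an {\em arbitrary} strongly Weinstein OBD forms a pencil with a Donaldson section.

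Several other ideas are borrowed. Contact pencils are due to Presas \cite{Pr}. Lefschetz fibrations on Weinstein domains were built from Donaldson sections by Giroux and Pardon \cite{GP}, and the Weinstein structure defined by such a section is studied in \cite{Gi17}. Markov moves lift to Hopf plumbings in branched covers \cite{MM}, and half twists lift to Dehn twists in Lefschetz fibrations \cite{AMP}. Pages are lifted to complex curves in the symplectization in \cite{Ab}. Our use of $J$-convexity follows \cite{CE}, and writing a Liouville form as $d\phi\circ S$ follows \cite{Ci}. Like Auroux \cite{Au}, we only ask sections to avoid sets of excess codimension. We globalize with the local lemma instead of Donaldson's iteration; we know of no earlier use of it for this purpose.

\step{Organization of the paper.} Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:proof} reduces Theorem~\ref{thm:main} to three statements, which are proved in Sections~\ref{sec:braids}, \ref{sec:pencils} and \ref{sec:flat}.

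\section{Preliminaries}\label{sec:prelim}

As in \cite[Section 2.2]{BCHH}, a vector field $Z$ is {\em gradient-like} for $\phi$ if it is a Riemannian gradient of $\phi$ near the critical points and $d\phi(Z)>0$ elsewhere. It is then the gradient for a global metric. In a family of Weinstein domains, the functions and metrics are understood to vary smoothly. We write $D\subset\C$ for the closed unit disk.

\subsection{Books}

A {\em book} is a smooth family $(P_\theta,\lambda_\theta,\phi_\theta)$, $\theta\in S^1$, of Liouville domains whose Liouville fields are gradient-like for $\phi_\theta$, together with an extension of the family of contact manifolds $\p P_\theta$ over $D$.

Books are a standard way to record OBDs \cite{Gi02,vK}. Gray stability over $D$ identifies all the boundaries with one contact manifold $B$. After collars are added, $\lambda+k\,d\theta$ is a contact form on the mapping torus for $k\gg0$, and it extends over $B\times D$. Conversely, a strongly Weinstein OBD can be put in this form by normalizing it near the binding and adding to the contact form a large multiple of $d\theta$, damped at the binding. The addition does not change the forms on the pages. By Gray stability, a homotopy of books gives, up to conjugation, a homotopy of OBDs of a fixed contact manifold.

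\subsection{Convex books}

\begin{lemma}\label{lem:sym}
Suppose that $d\phi=g(Z,\cdot)$ for a positive bilinear form $g$ whose skew part lies in the ideal generated by the components of $Z$. Then $Z$ is gradient-like for $\phi$.
\end{lemma}

\begin{proof}
Write the skew part as $a_{jk}=Z^ic_{ijk}$, and let $e_{ijk}=\frac12(c_{ijk}+c_{jik})$. The tensor $b_{jk}=Z^i(e_{ijk}+e_{ikj}-e_{jki})$ is symmetric, vanishes at the zeros of $Z$, and satisfies $b(Z,\cdot)=a(Z,\cdot)$. Near those zeros use the metric $g-a+b$.
\end{proof}

On an almost complex manifold put $d^c\phi=d\phi\circ J$. Call $\phi$ {\em convex} if $\omega=-dd^c\phi$ tames $J$. The Liouville field of $-d^c\phi$ then satisfies $d\phi=\omega(Z,J\cdot)$. The skew part of $\omega(\cdot,J\cdot)$ is obtained by applying $d\phi$ to the Nijenhuis tensor, so Lemma~\ref{lem:sym} applies.

A book is {\em convex} if $\lambda_\theta=-d^c\phi_\theta$ for a family of convex functions having the boundary as a regular top level. Convexity is an open condition. Hence, after a generic perturbation of the functions \cite{HW}, convex books are strongly Weinstein and their homotopies are strong homotopies. We make such perturbations without comment. We write $\simeq$ for strong homotopy up to conjugation, and $\sim$ for strong stable equivalence.

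\begin{lemma}\label{lem:convex}
For each strongly Weinstein OBD $\mathcal O$ there is a constant $C_0$ with the following property. For every $\ve>0$ there is a convex book $\simeq\mathcal O$ in which $J$ is $\ve$-close to a structure compatible with $\omega$, and the Hessian of $\phi$ has norm at most $C_0$ at the critical points. Norms are taken with respect to $\omega(\cdot,J\cdot)$.
\end{lemma}

\begin{proof}
Let $Z=\nabla_g\phi$, and define the $g$-skew operator $S$ by $d\lambda=g(\cdot,S\cdot)$. Then $\lambda=d\phi\circ S$. Let $\mathsf H$ be the Hessian operator of $\phi$. Modulo the ideal generated by the components of $d\phi$, differentiation gives $\mathsf HS+S\mathsf H\equiv S$. Thus $\mathsf H-\frac12$ anticommutes with $S$ modulo this ideal, and so commutes with analytic functions of $S^2$. It follows that $S_r=S|S|^{-r}$ satisfies $\mathsf HS_r+S_r\mathsf H\equiv S_r$.

Let $\chi$ be a cutoff equal to $1$ near the union of the critical sets of the pages. Choose it logarithmically, so that its support is small and $|d\chi|\,|d\phi|$ is small. For $\nu\in[0,1]$ set $\lambda_\nu=d\phi\circ S_{\nu\chi}$. Then $d\lambda_\nu-g(\cdot,S_{\nu\chi}\cdot)$ is small and lies in the ideal. So $\lambda_\nu$ is Liouville, and by Lemma~\ref{lem:sym} its Liouville field is gradient-like for $\phi$. Near the critical set $\lambda_1=-d^c\phi$ for $J=-S_1$, and $d\lambda_1(\cdot,J\cdot)=g$ at the critical points.

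Off the critical set, the equation $\lambda_1=-d^c\phi$ says that $J$ preserves the symplectic subbundle $\zeta=\ker\lambda_1\cap\ker d\phi$ and induces a prescribed positive structure on the rank two quotient. Close to the critical set $J$ is nearly compatible. There we cut off its small off-diagonal block with respect to $\zeta\oplus\zeta^\omega$ and retract $J|_\zeta$ to a compatible structure. We then extend by any compatible structure on $\zeta$.
\end{proof}

\subsection{The transverse Markov theorem}

Give $S^3\subset\C^2_{w_1,w_2}$ its standard contact structure and the open book $\arg w_1$, with {\em axis} $\{w_1=0\}$. A {\em braid} is an oriented link along which $\arg w_1$ increases.

\begin{theorem}[Orevkov--Shevchishin \cite{OS}]\label{thm:OS}
A transverse isotopy between two transverse braids can be deformed, with fixed ends, into an isotopy that consists of braids except at finitely many times. At each such time one strand crosses the axis by a positive Markov move or its inverse.
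\end{theorem}

This is the form in which the theorem is proved in \cite{OS}, where the resulting isotopy is called everywhere monotone.\footnote{That paper works in $\R^3$. To pass to $S^3$, first squeeze the two braids toward the circle $\{w_2=0\}$, and perturb the isotopy off the point $(0,-1)$. The Cayley transform is a contactomorphism from the complement of this point to $\R^3$. It changes $\arg w_1$ by the single-valued function $\arg(1+w_2)$, which does not affect the squeezed braids.}

\section{Proof of stabilization equivalence}\label{sec:proof}

We now prove Theorem~\ref{thm:main}, assuming Theorems~\ref{thm:pencil}, \ref{thm:exist} and \ref{thm:flat} below.

\step{Idea of proof.} Two holomorphic functions $u_1,u_2$ on the symplectization give two open books. Both are pulled back from $S^3$, where the discriminant of $(u_1,u_2)$ is a link braided about both coordinate axes. Rotating one axis to the other is a transverse isotopy, so the two books differ by positive Markov moves, and these lift to stabilizations (Step 1). For a sufficiently flat contact form, any two approximately holomorphic open books form such a pair with a common Donaldson section (Step 2). Every strongly Weinstein OBD is approximately holomorphic for some flat form (Step 3), and flat forms can be joined by a path.

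\subsection{Three main steps}

\step{Step 1: Pencils.} Let $U=D'\times\C$, where $D'\supset D$ is an open disk. Let $\Omega\subset U$ be a neighborhood of $\{|w_1|\le1,\ \max(|w_1|,|w_2|)\ge1\}$.

\begin{defn}\label{def:pencil}
A {\em pencil} consists of an almost complex $(2n+2)$-manifold $X$, a function $t:X\to(t_0,\infty)$ with $e^t$ convex, and a holomorphic map $\Pi=(u_1,u_2):X\to U$, subject to the following.
\begin{enumerate}[label=(P\arabic*)]
\item The map $(\Pi,t)$ is proper, and $t\ge t_0+1$ over $\Omega$. Over compact subsets of $U$, the slab $\{H\le t\le H+1\}$, with $J$ and $t-H$, converges smoothly as $H\to\infty$ to a product. Its fiber is compact, possibly empty, and contains no critical point of $t$.
\item Over $\Omega$, the structure $J$ is integrable near the critical points of $\Pi$, and there $u_2$ is a Morse function on the smooth level sets of $u_1$. The curve $\Delta\subset\Omega$ of critical values misses the axes, its branches meet only at isolated {\em double points}, and $\re(d\log w_2/d\log w_1)>0$ on every branch.
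\item For $\{i,j\}=\{1,2\}$ there is $t_i>t_0$ such that, on $\{|u_i|\le1,\ t\ge t_i\}$, the map $\Pi$ is a submersion and some vector field $V$ satisfies $Vu_i=0$, $Vt>0$ and $V|u_j|^2\ge0$. Moreover $u_2$ is bounded on $\{t\le t_1+1\}$, and $\sup|u_1|<1$ on $\{t\le t_2+1\}$.
\end{enumerate}
The convex book $\BB(u_i)$ has pages $\{u_i=e^{i\theta},\ t\le t_i\}$, function $e^t$, and boundary family $\{u_i=a,\ t=t_i\}$, $a\in D$.
\end{defn}

\begin{theorem}\label{thm:pencil}
For every pencil, $\BB(u_1)\sim\BB(u_2)$.
\end{theorem}

\step{Step 2: Flat geometries.} A {\em geometry} on $M$ is a contact form $A$ for $\xi$, a complex structure $J$ on $\xi$ tamed by $dA$, and a positive function $T$, the time scale. We write $R$ for the Reeb field and $g_J$ for the symmetric part of $dA(\cdot,J\cdot)$.

\begin{defn}
A geometry is {\em $\ve$-flat} if $T\ge\max(\ve^{-3},\ve^{-1}\log\max T)$ and each point $x$ is the center of an embedded chart $\{|z|<1/\ve,\ |\tau|<10T(x)\}\subset\C^n\times\R$ in which
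\[
A=d\tau+\tfrac12\im(\bar z\cdot dz),
\]
and in which $J-i$ and $\log T-\log T(x)$ have $C^{20}$-norm at most $\ve$ in the coordinates $(z,\tau/T(x))$.
\end{defn}

Distances in $M$ are measured by $g_J+A^2/T^2$. The {\em unit box} of a chart is $\{|z|\le1,\ |\tau|\le T\}$. A change of charts preserves $A$ and nearly preserves $J$, so near the center it is $O(\ve)$-close to a Heisenberg isometry. Estimates therefore pass between charts, with a change of constants.

On $M\times\R_t$ we use the metric $dt^2+A^2+g_J$ and the extension $J_0$ of $J$ with $J_0\p_t=R$. Since $-dd^ce^t=d(e^tA)$, the function $e^t$ is convex for every structure $C^1$-close to $J_0$. In a chart, the coordinates $z$ and
\[
z_0=\tau+i(|z|^2/4-t)
\]
are holomorphic up to $O(\ve)$. For $s:M\to\C$ we write $e^ts=e^{iz_0}\sigma(z,\tau)$.

A function of $(z,\tau/T)$ is {\em $C$-controlled} if it has $C^{10}$-norm at most $C$ and its $\bar\p_z$-derivative has $C^9$-norm at most $C\ve$. (The argument loses only a few derivatives.) We call $s$ a {\em $C$-section} if $\sigma$ is $C$-controlled on every unit box. It is {\em good} if it is a $C_n$-section and $|\sigma|+|\p\sigma|\ge\eta_n$ on every unit box. Here $\p=\p_z$, and $C_n,\eta_n$ are constants depending only on $n$, fixed in Section~\ref{sec:pencils}.

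\begin{defn}\label{def:defining}
A {\em defining function} with bounds $C,\,C(r)$ is a function $f:M\to\C$ transverse to zero, with an integer $N\ge1$, such that $F=f^N$ satisfies $|F|\le C$ and the following hold.
\begin{enumerate}[label=(F\arabic*)]
\item Over each unit box, $d(e^{t/N}f)$ is a nonvanishing multiple of a $t$-independent unit $1$-form $\beta$. In $(z,\tau/T)$, the coefficients of $\beta$ have $C^9$-norm at most $C$, and those of $\beta^{0,1}$ at most $C\ve$. For $0<\eta<1$, the zeros of $f$ in the box can be covered by $C\eta^{1-2n}$ balls of radius $\eta$.
\item Suppose that the center of a chart has distance at least $r\in(0,1)$ from $f^{-1}(0)$. Write $e^tF=e^{iz_0+G(z,\tau)}$, and let $\Lambda=1+|\p G|$ and $\rho=|\log|F||$ at the center. Then $(G-G(0))/\Lambda$ is $C(r)$-controlled on the ball of radius $r/2$, and
\[
\Lambda\le C(r)(1+\rho),\qquad \rho\le C(r)\,\ve T .
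\]
\end{enumerate}
\end{defn}

A good section is a defining function with $N=1$ and with bounds depending only on $n$. Indeed, it is uniformly transverse to zero, so $\rho$ and $\Lambda$ are bounded at distance $r$ from its zeros.

We will use the following correction of an almost complex structure. Let $\beta_1,\dots,\beta_k$ be $C^1$-bounded complex $1$-forms whose $(1,0)$-parts are uniformly independent and whose $(0,1)$-parts are $C^1$-small. Declare the new $(1,0)$-forms to be
\begin{equation}\label{eq:correct}
\operatorname{span}(\beta_1,\dots,\beta_k)\ \oplus\ \operatorname{span}(\beta_1^{1,0},\dots,\beta_k^{1,0})^\perp,
\end{equation}
where the complement is taken among the old $(1,0)$-forms. The new structure is $C^1$-close to the old one. The two agree where the $\beta_j^{0,1}$ vanish, and they agree on $\bigcap\ker\beta_j$ if this was a complex subspace.

In particular, for a defining function and small $\ve$, the function $u=e^{t/N}f$ is holomorphic for some structure $C^1$-close to $J_0$. Such structures form a convex set of Beltrami tensors. So for $H\gg0$ the pages $\{u=e^{i\theta},\ t\le H\}$ and the boundaries $\{u=a,\ t=H\}$ give a convex book $\BB(f)$, well defined up to homotopy.

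\begin{theorem}\label{thm:exist}
Fix bounds $C,\,C(r)$. If $\ve$ is small enough, then every $\ve$-flat geometry has a good section. Moreover, given defining functions $f_1,f_2$ with these bounds, the good section $s$ can be chosen so that for $j=1,2$ there is a pencil with $\BB(u_1)\simeq\BB(f_j)$ and $\BB(u_2)\simeq\BB(s)$.
\end{theorem}

\step{Step 3: Flattening an OBD.}

\begin{theorem}\label{thm:flat}
For each strongly Weinstein OBD $\mathcal O$ of $(M,\xi)$ there are bounds $C,\,C(r)$ such that, for every $\ve>0$, some $\ve$-flat geometry has a defining function $f$ with these bounds and with $\BB(f)\simeq\mathcal O$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\mathcal O_0,\mathcal O_1$ be given. Fix bounds that serve for both in Theorem~\ref{thm:flat} and that exceed those of a good section by a large factor. Take $\ve$ small. By Theorems~\ref{thm:pencil} and \ref{thm:exist}, all defining functions with these bounds in an $\ve$-flat geometry $\mathcal G$ give the same class $c(\mathcal G)$ under $\sim$.

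A good section for $\mathcal G$ remains a defining function with these bounds in all nearby geometries, and its book changes by a homotopy. So $c$ is constant along paths of $\ve$-flat geometries. By Theorem~\ref{thm:flat}, $\mathcal O_i\in c(\mathcal G_i)$ for some $\ve/2$-flat geometries $\mathcal G_i=(A_i,J_i,T_i)$.

It remains to join $\mathcal G_0$ to $\mathcal G_1$. The geometry $(kA_i,J_i,kT_i)$ is $\ve$-flat for all $k\ge1$, by rescaling and restricting charts. Once $k$ is large we may lower $kT_i$ to the constant $\sqrt k$, interpolating the logarithms. Choose a path $(A_\nu,J_\nu)$ from $(A_0,J_0)$ to $(A_1,J_1)$ along which $J_\nu$ is compatible, apart from short initial and final segments that retract $J_i$ to a compatible structure. By compactness, all the geometries $(kA_\nu,J_\nu,\sqrt k)$ are $\ve$-flat for large $k$. Hence $c(\mathcal G_0)=c(\mathcal G_1)$. \qed

\section{Pencils and braids}\label{sec:braids}

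In this section we prove Theorem~\ref{thm:pencil}. Each branch of $\Delta$ is locally a graph $w_2=g(w_1)$, and we call $c=w_2-g(w_1)$ its {\em equation}. By the Morse lemma there are holomorphic coordinates $(u_1,y)$ near the corresponding critical point in which
\[
c\circ\Pi=q(y):=y_1^2+\dots+y_n^2 .
\]

\subsection{Pulling back a pencil}

\begin{defn}
A {\em probe} is a smooth map $p:S^3\to\Omega$ such that the axis misses $\Delta$, and each page is positively transverse to each branch of $\Delta$. We also require a smooth family of complex structures on the pages for which $c\circ p$ is holomorphic near its zeros, for every branch.
\end{defn}

The last requirement is automatic away from the double points of $\Delta$. It holds near a double point if the pages are mapped into complex curves there.

Identify $S^3$ with $\p(D\times D)$ so that $D\times\p D$ is a thin tube about the axis. Extend $p$ to a map $D\times D\to U$; since $U$ is convex, the extension is unique up to homotopy. Extend the complex structures to all the disks $\{a\}\times D$. Put
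\[
P_a=\{(\zeta,x)\in D\times X: p(a,\zeta)=\Pi(x)\},\qquad \pi(\zeta,x)=\zeta .
\]
For $|a|=1$ this is a smooth manifold. For $|a|<1$ we only use the parts where $\zeta$ is near $\p D$ or $t$ is large, and there $\pi$ is a submersion.

Choose an almost complex structure on $P_a$ which is the given one on the fibers and makes $\pi$ holomorphic. Require also that $e^t$ be convex near the singular points of $\pi$, and that the structure be close to the product on the slab $\{H\le t\le H+1\}$, where $H$ is large. Given the structure on $D$, these conditions are convex. They can be met locally, hence globally. At a singular point, use $y$ as a holomorphic coordinate on $P_a$. Then $u_1$ is a smooth function of $q(y)$, so it is pluriharmonic to second order, and $e^t$ is convex at $y=0$.

Let $\psi:D\to[0,1]$ be strictly subharmonic with $\psi|_{\p D}=1$. Let $\chi(t)$ be a nondecreasing convex function of $e^t$ with $\chi=0$ for $t\le0$ and $\chi(1)=2$. Set
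\begin{equation}\label{eq:Phi}
\Phi=\chi(t-H)+\psi(\zeta)+\delta e^t .
\end{equation}
Take $H$ large and then $\delta>0$ small. Then $\Phi$ is convex on $\{t\le H+1\}$. Indeed, on the slab the structure is nearly a product, so $\psi$ absorbs the error in the first term. Near the singular points $e^t$ is convex. Elsewhere $e^t$ is convex on the fibers and $\psi$ dominates in the other directions.

The level $\{\Phi=1\}$ is regular for every $a\in D$. Where $t\ge H$, differentiate along the fibers. Where $t\le H$, the point $\zeta$ is near $\p D$, and there $d\psi\ne0$. Thus the domains $\{\Phi\le1\}$ form a convex book $\BB(p)$. All choices can be made in families, so up to homotopy $\BB(p)$ depends only on the homotopy class of the probe.

\begin{lemma}\label{lem:ends}
Let $p_1(a,\zeta)=(a,b\zeta)$ with $b\gg1$, and let $p_2(a,\zeta)=(\zeta,a)$. Then $p_1,p_2$ are probes and $\BB(p_i)\simeq\BB(u_i)$.
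\end{lemma}

\begin{proof}
By (P3), $t>t_i$ over $p_i(D\times\p D)$, so this set misses $\Delta$. The disks are holomorphic, and transverse to $\Delta$ by (P2). Each $P_a$ is a complex hypersurface of $X$, and we use the induced structure. Take $\psi$ increasing in $|\zeta|$ and less than $\frac12$ on $\{t\le t_i+1\}$.

Consider the convex functions $\chi(t-H)+\nu\psi+\delta e^t$. First let $\nu$ go from $0$ to $1$ with $H=t_i$, and then let $H$ grow. The level $1$ always lies in $\{t\ge t_i\}$, where $V$ shows that it is regular for all $a\in D$. This homotopy ends at $\BB(p_i)$. It starts at the book of a convex reparametrization of $e^t$, which is homotopic to $\BB(u_i)$.
\end{proof}

\subsection{Markov moves are stabilizations}

\begin{lemma}\label{lem:markov}
Let $p,p'$ be probes that agree outside a ball $\mathbb B$ and map $\mathbb B$ into a small bidisk about a smooth point of $\Delta$. Suppose that the braid $p'^{-1}(\Delta)$ is obtained from $p^{-1}(\Delta)$ by a positive Markov move on a single strand in $\mathbb B$. Then $\BB(p')$ is strongly homotopic to a stabilization of $\BB(p)$.
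\end{lemma}

\begin{proof}
On the bidisk use the coordinates $(c',c)$, where $c'=w_1-\text{const}$. We first note the following.
\begin{itemize}
\item[($*$)] Suppose that two maps from a ball of dimension $2$ or $3$ to the bidisk agree near the boundary, and that their components $c_0,c_1$ cut out the same cooriented submanifold transversely. Then they are homotopic, rel boundary, through such maps.
\end{itemize}
Indeed, since $GL^+(2,\R)/\C^*$ is contractible, we may deform $c_1$ near its zeros until $c_1/c_0$ is smooth and nonvanishing. Then $c_1=e^kc_0$ with $k=0$ near the boundary. Use $e^{\nu k}c_0$, and interpolate $c'$ linearly.

\step{Step 1: Adding a handle.} Deform $p$ to be constant near a point of the axis in $\mathbb B$. In a small half-disk at that point, change $c\circ p$ in the same way on every page so that it acquires one positive zero. Call the new probe $p^+$. Its braid has one more component, a meridian of the axis.

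Choose $\psi$ so that $\{\psi\le\frac12\}$ is the old disk, which omits the half-disk, and so that $\psi$ has no critical points outside it. Then the domains $\{\Phi\le\frac12\}$ form $\BB(p)$. For all $a\in D$ and small $\delta$, the cobordism $\{\frac12\le\Phi\le1\}$ has exactly one critical point. It lies near the new singular point, where $\Phi$ is a small perturbation of the real part of a holomorphic Morse function, so it has index $n$. Thus, if $\BB(p)=(W,\mu)$, then $\BB(p^+)$ is obtained by attaching one Weinstein $n$-handle $h$ to every page, and its monodromy is $\mu$ extended by the identity.

\step{Step 2: Inserting a half twist.} For $\theta$ in a short interval $I$, bring the old strand close to the new one, keeping it inside the old disk. By ($*$) we may assume that, for $\theta\in I$ and in a local coordinate $\zeta$ on the page,
\[
c'=0,\qquad c=\varrho-\zeta^2 ,
\]
where $\varrho>0$ is small and $-\sqrt\varrho$ is the old zero. We take $\psi$ to be invariant under conjugation of $\zeta$ and increasing along the real axis near $0$.

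As $\theta$ crosses the middle of $I$, replace $\varrho$ by $\varrho e^{i\vartheta}$ with $\vartheta$ running from $0$ to $2\pi$, and damp this change for $|\zeta|\gg\sqrt\varrho$. Call the result $p''$. Its braid is the old strand joined to the meridian by one positive crossing, which is the positive Markov move. By ($*$), $p''$ is homotopic to $p'$.

Near the two singular points, the inserted loop of pages is
\[
\{\zeta^2+q(y)=\varrho e^{i\vartheta}\}\subset\C^{n+1}.
\]
It bounds a Lefschetz fibration with one node. By the Picard--Lefschetz theorem \cite[Proposition 1.15]{Se}, its monodromy is the positive Dehn twist along the vanishing sphere $L=\{\zeta^2+q(y)=\varrho\}\cap\R^{n+1}$. So $\BB(p'')=(W\cup h,\mu\circ\tau_L)$.

\step{Step 3: Identifying $L$.} Near $L$ we have $\Phi=\psi(\zeta)+\delta\phi(y)$ with $\phi$ convex. We deform $\phi$ to $|y|^2$ plus a constant. These deformations are made near $(\zeta,y)=0$ and are damped toward the ends of $I$.

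First, a logarithmic cutoff deforms $\phi$ through convex functions until $\phi=\phi(0)+\re\ell(y)+|y|^2$ near $0$, with $\ell$ complex linear. Next take a cutoff $\kappa$ supported in this region and equal to $1$ near $0$. Replace $(\lambda,\Phi)$ by
\[
\big(\lambda-\nu\delta\,d(\kappa\im\ell),\ \Phi-\nu\delta\kappa\re\ell\big),\qquad \nu\in[0,1].
\]
We choose $\varrho$ after the cutoffs, so that $\kappa=1$ near $L$, and we choose $\delta$ last. The symplectic form does not change. Where $\kappa$ is locally constant, the pair still comes from a convex function. Elsewhere $\pi$ is a submersion, and the derivative of $\Phi$ along the Liouville field is $|d\psi|^2+O(\delta)>0$. So this is a strong homotopy, and it respects the decomposition in Step 1.

Now, for $\vartheta=0$, complex conjugation preserves the Liouville field near $L$. Hence this field is tangent to $L$, and it flows on $L$ from the critical point $(-\sqrt\varrho,0)$ to the critical point $(\sqrt\varrho,0)$. Therefore $L\cap W$ is the cocore of an $n$-handle of $W$, which is a regular disk, and the rest of $L$ is the core of $h$.
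\end{proof}

\subsection{Proof of Theorem~\ref{thm:pencil}}

Let $\Gamma$ be a monotone arc in the $(|w_1|,|w_2|)$-quadrant that joins the two axes and meets them perpendicularly. Suppose that the corresponding sphere $S_\Gamma$ lies in $\Omega$.

The link $K_\Gamma=\Delta\cap S_\Gamma$ is braided about both axes. Indeed, $S_\Gamma$ has conormal $x_1\,d\log|w_1|+x_2\,d\log|w_2|$ with $x_1,x_2\ge0$. If $k=d\log w_2/d\log w_1$ is the slope of a branch, then $K_\Gamma$ has a tangent vector on which
\[
d\arg w_1=\re\frac1{x_1+x_2k}>0,\qquad d\arg w_2=\re\frac k{x_1+x_2k}>0 .
\]

Move $S_\Gamma$ from the rounded boundary of $D\times bD$ to the rounded boundary of $D\times D$. After a slight adjustment, the last sphere contains no double point. Only finitely many double points are crossed. We arrange that $|w_1|$ is constant along $\Gamma$ near each of them when it is crossed, so that the pages of $\arg w_1$ are complex curves there. The open books $\arg w_1$ then form a path of probes starting at $p_1$.

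Identify the last sphere with the round $S^3$, preserving both arguments. Its open books $\arg w_1$ and $\arg w_2$ give probes homotopic to $p_1$ and $p_2$. Its link $K$ is embedded, and it is transverse because both arguments increase along it. A path in $U(2)$ from the identity to $(w_1,w_2)\mapsto(w_2,w_1)$ moves $K$ by a transverse isotopy between braids.

Deform this isotopy as in Theorem~\ref{thm:OS}. As the deformation fixes the ends, the new isotopy extends to an ambient isotopy $\Theta_\nu$ with the same endpoints as the unitary path. The maps $\Theta_\nu^{-1}:S^3\to S^3\subset\Omega$ are probes except at finitely many times, and Lemma~\ref{lem:markov} applies across each of those times. Hence $\BB(p_1)\sim\BB(p_2)$, and Lemma~\ref{lem:ends} finishes the proof. \qed

\section{Construction of pencils}\label{sec:pencils}

In this section we prove Theorem~\ref{thm:exist}. All constants depend only on $n$ and on the given bounds, and $\ve$ is chosen last.

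\subsection{Avoiding linear conditions}

Choose a maximal set of points of $M$ at mutual distance at least $\frac12$, with a chart at each. We call this set the {\em net}; its unit boxes cover $M$. Write $j\sigma=(\sigma,\p\sigma,\p\p\sigma)$.

\begin{lemma}\label{lem:LLL}
For each box of the net, let a set of pairs $(x,e)$ be given, with $x$ in the box and $e$ in some metric space. Assume that it can be covered by $C\eta^{-d}$ balls of radius $\eta$, for all $\eta<1$. To each pair assign a linear map $\mathcal L_{x,e}$ from the space of jets onto $\C^k$. Assume that these maps and some right inverses have norm at most $C$, and that $|\mathcal L_{x,e}j|$ is $C|j|$-Lipschitz in $(x,e)$.

If $d<2k$ are integers, then for each $\delta>0$ there is $\eta=\eta(n,C,d,k,\delta)>0$ with the following property. One can add a $\delta$-section to any $C$-section so that $|\mathcal L_{x,e}\,j\sigma(x)|\ge\eta$ for all the given pairs.
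\end{lemma}

\begin{proof}
Let $\kappa$ be a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2)$. In the chart of each net point consider the peak sections
\[
\kappa(2\ve|z|)\,\kappa(|\tau|/T)\,z^m e^{i\tau-|z|^2/4},\qquad |m|\le2 .
\]
On their own box they give $\sigma=z^m$. On a box at $z$-distance $\varrho$ they are $O(e^{-\varrho^2/8})$-controlled. By volume, $O(\varrho^{2n})$ net points within that distance contribute to a given box. So any combination with coefficients of modulus at most $c\delta$ is a $\delta$-section, for a suitable $c=c(n)$.

Choose the coefficients independently and uniformly in that disk. On each box, keep only the peaks within distance $\varrho=C'\sqrt{\log(1/\eta)}$, where $C'$ is so large that the others change $\mathcal L_{x,e}\,j\sigma$ by less than $\eta$. Call the box {\em bad} if the truncated sum satisfies $|\mathcal L_{x,e}\,j\sigma(x)|<2\eta$ for some pair.

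The monomials of the box itself realize all jets. So for a fixed pair, the probability that this quantity is $O(\eta)$ is $O(\eta^{2k})$. By the Lipschitz and covering assumptions, a box is bad with probability $\mathsf p=O(\eta^{2k-d})=O(\eta)$. This event is independent of all but $\mathsf d=O(\varrho^{4n})$ of the others, namely those that share a coefficient with it.

The Lov\'asz local lemma \cite{EL} says that with positive probability none of the events occurs, provided that $4\mathsf p\mathsf d\le1$. This holds for small $\eta$.
\end{proof}

Apply the lemma to the zero section with $\mathcal L=(\sigma,\p\sigma)$, $d=2n+1$ and $k=n+1$. We obtain a section with $|\sigma|+|\p\sigma|$ bounded below. Fix $C_n,\eta_n$ so that this section and its small perturbations are good.

\subsection{Transversality to a defining function}

Let $f$ be a defining function. Let $\Psi$ be the class of the $(1,0)$-part of $e^{-t}d(e^ts)$ modulo $\beta^{1,0}$. It is a section of a complex bundle of rank $n$ over $M$. In a chart, up to a unit factor and an error $O(\ve)$, it is the class of $i\sigma\,dz_0+\p\sigma$.

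\begin{lemma}\label{lem:trans}
A good section $s$ can be chosen so that, for $f=f_1$ and $f=f_2$ and a uniform $\eta>0$:
\begin{enumerate}[label=(T\arabic*)]
\item $|\Psi|\ge\eta$ within distance $\eta$ of $f^{-1}(0)$;
\item where $|\Psi|<\eta^2$, the $z$-derivative of $\Psi$ has an inverse of norm at most $1/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:LLL} three times for each function. Each perturbation is taken so small that it preserves the earlier estimates.

First take $\mathcal L=\Psi$ at the points of $f^{-1}(0)$. Here $d=2n-1$ and $k=n$. This gives (T1), and from now on we work at a fixed distance from $f^{-1}(0)$, where (F2) applies. There $\Psi$ is, up to $O(\ve)$, the class of $(\sigma,\p\sigma)$ modulo $(1,\p G)$.

Next, where $|\p G|\ge1$, let $E=\ker\p G$. Take
\[
\mathcal L_{x,e}=\big(\sigma,\ \p\sigma|_E,\ \p_e(\p\sigma|_E)\big),
\]
where $e$ is a unit vector of $E$ up to phase. Here $d=4n-3$ and $k=2n-1$. (If $n=1$ this step is omitted.) In a suitable frame,
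\[
\Psi=(\sigma,\p\sigma|_E)+O(1/\Lambda)+O(\ve)\quad\text{in }C^1 .
\]
Where $(\sigma,\p\sigma|_E)$ is small, its derivative is nearly block triangular. One diagonal block is the derivative of $\sigma$ normal to $E$, which is bounded below since $s$ is good. The other is the derivative of $\p\sigma|_E$ along $E$, which we have just made uniformly invertible. So (T2) holds where $\Lambda\ge\Lambda_0$, for a uniform constant $\Lambda_0$.

Finally, where $\Lambda\le2\Lambda_0$, represent $\Psi$ by $\p\sigma-\sigma\,\p G$. Take $\mathcal L_{x,e}=(\Psi,\p_e\Psi)$, where $e$ is a unit vector of $\C^n$ up to phase. Here $d=4n-1$ and $k=2n$. This gives (T2) in the remaining region, since the antiholomorphic derivatives are $O(\ve)$.
\end{proof}

\subsection{Making the pair holomorphic}

Fix $f$ and $s$ as in Lemma~\ref{lem:trans}. It remains to construct the pencil. Put $t_2=\log\max T$. At a fixed distance from $f^{-1}(0)$, condition (F2) and flatness give
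\begin{equation}\label{eq:slow}
\Lambda+\rho+t_2=O(\ve T).
\end{equation}

\step{Step 1: Coordinates along the polar link.} By (T1), (T2) and the implicit function theorem, $K=\Psi^{-1}(0)$ is a link at distance at least $\eta$ from $f^{-1}(0)$. In charts it is a union of graphs $z=z(\tau/T)$ with bounded derivatives. It has disjoint tubular neighborhoods of a uniform radius, and $|\Psi|$ is bounded below outside tubes of any fixed smaller radius.

Parametrize each component by $\tau$ so that $A(\p_\tau)=1$. Its length is at least $T$. Hence $\xi$ has a periodic, nearly unitary frame along it that turns at the rate $O(1/T)$ relative to the Reeb flow. Exponentiate this frame for the metric $A^2+g_J$, to get coordinates $(z,\tau)$ on the whole tube.

Up to $O(\ve)$, these coordinates differ from a chart by a Heisenberg isometry that depends on $\tau/T$ with bounded derivatives. So $\sigma$ and $G$, recomputed in them, satisfy the same estimates as before. Also $J_0$ is $O(\ve)$-close in $C^1$ to the integrable structure with coordinates $(z_0,z)$. Fix a uniform radius $r_1$ well inside the tubes. Let $J_1$ be this integrable structure for $|z|\le r_1/2$, interpolated to $J_0$ for $|z|\ge r_1$.

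\step{Step 2: Holomorphic approximation.} Replace $\sigma$ and $G$ by their Cauchy integrals in $z$ over a fixed torus in the tube. By the Cauchy--Pompeiu formula this changes them by $O(\ve)$ and $O(\ve\Lambda)$.

Next use the variable $v=\int d\tau/T$, in which $\log T$ and $\log\Lambda$ are Lipschitz. Convolve the two functions, and also the function $\tau(v)$, with a Gaussian of width $\sqrt\ve$. The results are entire in $v$. On $|\im v|\le\sqrt\ve$ they differ from the original values at $\re v$ by $O(\sqrt\ve)$, $O(\sqrt\ve\Lambda)$ and $O(\sqrt\ve\,T)$ respectively. The smoothed $\tau(v)$ has derivative $T(1+O(\sqrt\ve))$, so we may invert it and substitute.

We obtain holomorphic functions $\hat\sigma,\hat G$ of $(z_0,z)$ on $\{|z|\le r_1,\ |\im z_0|\le\sqrt\ve\,T/2\}$ with
\begin{equation}\label{eq:approx}
\begin{gathered}
\hat\sigma-\sigma=O(\sqrt\ve),\qquad \hat G-G=O(\sqrt\ve\Lambda),\\
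\p_{z_0}\hat\sigma=O(1/T),\qquad\p_{z_0}\hat G=O(\Lambda/T).
\end{gathered}
\end{equation}
The same bounds hold after two further derivatives. All the operations commute with going once around the tube, so $e^{iz_0}\hat\sigma$ and $\hat G-G$ are single valued.

Take a cutoff $\kappa$ in $z$ and $\im z_0/(\sqrt\ve\,T)$, supported in this region and equal to $1$ on the region of half the size. Put $\sigma'=\sigma+\kappa(\hat\sigma-\sigma)$ and $G'=G+\kappa(\hat G-G)$. These define compactly supported modifications $u_2$ of $e^ts$ and $F'$ of $e^tF$. Since $\Lambda=O(1+\rho)$, we still have $|F'|=O(e^t)$.

Choose $a_0=O(e^{t_2})$, $a_0\ge1$, with $|F'|\le a_0/2$ on $\{t\le t_2+1\}$. Set
\[
u_1=a_0^{-1/N}e^{(G'-G)/N}e^{t/N}f,\qquad X=\{|F'|<2a_0,\ t>-t_2\},
\]
so that $u_1^N=F'/a_0$. Let $\Omega$ be the part of $U=\{|w_1|^N<2\}$ where $|w_1|^N>\frac12$ or $|w_2|>\frac12$.

\step{Step 3: The almost complex structure.} By \eqref{eq:slow}, the points of $X$ over the tubes have $|t|=O(\ve T)$. So $\Pi=(u_1,u_2)$ is exactly $J_1$-holomorphic on the part of $X$ with $|z|\le r_1/2$.

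By \eqref{eq:approx}, the normalized differentials of $u_1$ and $u_2$ differ from the original ones by $O(\sqrt\ve)$ in $C^1$. Outside $\{|z|<r_1/4\}$ they are therefore uniformly independent, with $(0,1)$-parts $O(\sqrt\ve)$. Correct $J_1$ there by \eqref{eq:correct}. This does nothing on the overlap $r_1/4\le|z|\le r_1/2$. We obtain a structure on $X$ for which $\Pi$ is holomorphic. It is $C^1$-close to $J_0$, so $e^t$ is convex.

\step{Step 4: Verification of (P1).} Properness is clear. Over $\Omega$, the function $t$ is bounded below by a uniform constant, because $|F'|+|u_2|=O(e^t)$.

As $t\to\infty$ over a compact subset of $U$, we approach the base locus $\{f=s=0\}$. It lies outside the tubes. By (T1), the functions $(f,s)$ are normal coordinates to it. Near it, $J$ is invariant under translation in $t$, and $(u_1,u_2)$ is obtained from $(f,s)$ by dilations that tend to infinity with $t$. So in the coordinates $(u_1,u_2)$ the slabs converge to a product.

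\step{Step 5: Verification of (P2).} All critical points lie in $\{|z|<r_1/4\}$. They are the zeros of a section $C^1$-close to $\Psi$ whose $z_0$-derivative is $O(1/T)$. By (T2) they form transversely cut out graphs $z=z(z_0)$ with $dz/dz_0=O(1/T)$.

At a critical point the vector $(i\sigma'+\p_{z_0}\sigma',\p\sigma')$, which has length at least $\eta_n/4$, is proportional to $(i+\p_{z_0}G',\p G')$. By \eqref{eq:slow} and \eqref{eq:approx} this gives
\begin{equation}\label{eq:lower}
|\sigma'|\ge c/\Lambda
\end{equation}
for a uniform $c>0$. Along the critical curve we then have
\[
\frac{d\log F'}{dz_0}=i+O(\Lambda/T),\qquad\frac{d\log u_2}{dz_0}=i+O(\Lambda/T).
\]
So $\Delta$ misses the axes and has slope $N(1+O(\ve))$. The critical curve is cut out transversely and is transverse to the level sets of $u_1$, which is the Morse condition.

Finally, add to $\hat G$ on each tube an arbitrarily small trigonometric polynomial in $z_0$. To first order this displaces each branch of $\Delta$ by the value of the polynomial, and these values can be varied independently at distinct points. For a generic choice no two branches coincide, so the double points are isolated.

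\step{Step 6: Verification of (P3).} Consider $\{|u_2|\le1,\ t\ge t_2\}$. It contains no critical point, by \eqref{eq:lower} and \eqref{eq:slow}. On it $\p_tu_2=O(e^t/T)$, while $|du_2|\ge ce^t$. So there is a vector field $V=\p_t+Y$ with $Vu_2=0$ and $|Y|=O(1/T)$. In particular $Vt>0$.

Over the tubes, $V\log|F'|=1+O(\Lambda/T)>0$. Outside the inner tubes, uniform independence lets us choose $Y\in\ker du_1$, and then $V|u_1|^2=\p_t|u_1|^2\ge0$. Patch these choices by a partition of unity.

For $t_1$ large, the set $\{|u_1|\le1,\ t\ge t_1\}$ lies over an arbitrarily small neighborhood of $f^{-1}(0)$. There the two differentials are independent, by (T1). So we can take $V=\p_t+Y$ with $Vu_1=0$, $Y\in\ker du_2$ and $Y$ small. The two bounds in (P3) hold by construction.

\step{Step 7: The two books.} The estimate on $V$ in Step 6 shows that every level $t\ge t_2$ is regular on $\{u_2=a\}$, $a\in D$, in all of $M\times\R$. So we may raise the boundaries of both books above the support of $\kappa$. Now replace $\kappa$ by $\nu\kappa$ and let $\nu$ decrease to $0$. The differential of each function separately stays nonzero and nearly of type $(1,0)$. Correcting the structure by \eqref{eq:correct} for that one function gives homotopies $\BB(u_1)\simeq\BB(f)$ and $\BB(u_2)\simeq\BB(s)$. The constant $a_0$ only translates the first book in $t$. This proves Theorem~\ref{thm:exist}. \qed

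\section{Flattening an open book}\label{sec:flat}

In this section we prove Theorem~\ref{thm:flat}. We make the monodromy slow and the rotation about the binding comparatively fast.

\subsection{The geometry}

Take a convex book $(W_\theta,J,\phi)$ from Lemma~\ref{lem:convex}, with $\ve/10$ in place of $\ve$, and complete its pages. We may assume that $\phi\ge1$, and that on the end $B\times[1,\infty)_r$ we have
\[
\lambda=r\alpha,\qquad\phi=2\sqrt r+\text{const},
\]
independently of $\theta$. We may also assume that on the end $J$ restricts to a fixed compatible structure on $\xi_B=\ker\alpha$ and sends $\p_r$ to a multiple of the Reeb field $R_B$ of $\alpha$. Extend $\lambda$ to a $1$-form on the mapping torus, equal to $r\alpha$ on the end.

Let $k(r)$ be nondecreasing, zero near $r=1$ and on the compact part, and equal to $r$ for $r\ge2$. For a large integer $m$ put $N=m^4$, and on $\{r<N\}$ define
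\[
A=m\lambda+(N-k)\,d\theta,\qquad \rho=m\phi-\tfrac N2\log(1-k/N),\qquad f=e^{i\theta-\rho/N}.
\]
With $w=\sqrt{N-r}\,e^{i\theta}$, both $A$ and $f$ extend smoothly over the binding $B\times\{w=0\}$. The result is the contact manifold of the book, which we identify with $(M,\xi)$. Note that $\rho=|\log|F||$, as in (F2).

On the end, redefine $J\p_r=(\rho'/mr)R_B$. This is a homotopy of the book, after which
\begin{equation}\label{eq:page}
A|_{W_\theta}=-d^c\rho .
\end{equation}
Transfer $J$ from the pages to $\xi$ by projecting along $R$. Near the binding, $\xi$ is the sum of $\xi_B$ and a plane field projecting isomorphically to the $w$-disk. On this plane field $J$ is the pullback of $i$ by $f$. So $J$ extends smoothly over the binding.

On the compact part, $R=Y/(N+O(m))$ for a fixed vector field $Y$ with $d\theta(Y)=1$. On the end,
\[
R=\frac{\p_\theta+k'R_B/m}{N-k+rk'} .
\]
Consequently
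\begin{equation}\label{eq:freq}
R\log F=i+O(m^{-3})\ \text{ everywhere},\qquad R\log F=i\ \text{ for }r\ge2 .
\end{equation}
Let $T=m^2$ on the compact part and for $r\le m$, and let $T=m^{9/2}$ for $r\ge2m$. Interpolate $\log T$ by a fixed cutoff function of $r/m$.

\subsection{Flatness}

On the compact part, $g_J$ is $m$ times a fixed metric on the pages. On the end it is
\[
mr\,g_{\xi_B}+\frac{\rho'}r\,dr^2+\frac{m^2r}{\rho'}\,\alpha^2,
\qquad \rho'=\frac m{\sqrt r}+\frac N{2(N-r)}\ \text{ for }r\ge2 .
\]
For $r\le N/2$, this metric varies only on the length scale $\sqrt{r\rho'}$, which is at least of order $\sqrt m$. For $r\ge N/2$, use instead the transversal formed by a small disk in $B$ transverse to $R_B$ times the $w$-disk. On the $w$-disk the metric is comparable to $|dw|^2$ and varies on the scale $\sqrt N$. So for large $m$ every point has a transversal Darboux ball of radius $1/\ve$ on which $J$ and $\log T$ satisfy the required estimates.

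Flow this ball for time $\pm10T$ to obtain a chart. Where $r\le m$, the angle $\theta$ changes by $O(m^{-2})$. Where $r\ge2$, the flow is a rotation in $\theta$, which is a symmetry, composed with the flow of $R_B$ for time $O(m^{-1/2})$. In both cases $J$ changes by $o(1)$, together with its derivatives in $(z,\tau/T)$.

The chart is embedded. This is clear where $T=m^2$. Where $r\ge m$, use the second kind of transversal. The flow of $R_B$ runs for too short a time to return to it. The ball embeds in it because, for $m\le r\le N/2$, the circles $|w|=\text{const}$ have length $2\pi\sqrt{r/\rho'}\ge m^{1/4}$. Thus the geometry is $\ve$-flat for large $m$.

\subsection{The defining function}

By \eqref{eq:page} and \eqref{eq:freq}, the form $d\log F|_\xi$ is complex linear up to a relative error $O(m^{-3})$. Moreover $T\p_\tau G=O(1/m)$. So the estimate on $G$ in (F2) follows once the derivatives of $\rho$ of positive order, in $(z,\tau/T)$, are $O(\Lambda)$. Here $\Lambda$ is comparable to $1+|d\rho|$. There are three regions.
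\begin{itemize}
\item On the compact part $|d\rho|=\sqrt m\,|d\phi|$, where the second norm is taken in the fixed metric. The second derivatives of $\rho$ are those of $\phi$ in that metric. They are at most $C_0+1$ near the critical set, and at most $\Lambda$ elsewhere when $m$ is large. The higher derivatives tend to zero.
\item For $r\le N/2$ on the end, $|d\rho|=\sqrt{r\rho'}$, and each further derivative gains a factor comparable to $1/\sqrt{r\rho'}$.
\item For $r\ge N/2$, the derivatives of order $j$ are $O(N/|w|^j)$, and $|d\rho|$ is comparable to $N/|w|$.
\end{itemize}
At a fixed distance from the binding, these formulas also give $\Lambda=O(\rho)$. We have $\rho=O(m^{3/2})$ for $r\le2m$ and $\rho=O(N\log N)$ elsewhere, so $\rho\le\ve T$ for large $m$. This proves (F2).

Away from the binding, (F1) follows with $\beta$ proportional to $i\,dz_0+dG$. Near the binding, $\sqrt N e^{-i\tau/N}f$ is a nearly linear complex coordinate on the transversal, and $\beta$ is nearly a multiple of its differential. This gives (F1) there. Once $m$ is large, all the bounds depend only on $C_0$, and not on $\ve$.

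Finally, the level sets $\{e^{t/N}f=e^{i\theta}\}$ are the graphs $t=\rho$ over the pages $W_\theta$. By \eqref{eq:page} they are $J_0$-complex, and the induced structure is $J$. The correction \eqref{eq:correct} does not change it. So $\BB(f)$ is the book $(W_\theta,J,e^\rho)$, with its boundary family $B\times\{w\}$. Interpolating linearly between the convex functions $e^\rho$ and $\rho$ gives $\BB(f)\simeq\mathcal O$. This proves Theorem~\ref{thm:flat}, and with it Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{BCHH}

\bibitem[Ab]{Ab} C.~Abbas, \emph{Holomorphic open book decompositions}, Duke Math. J. \textbf{158} (2011), 29--82.

\bibitem[Au]{Au} D.~Auroux, \emph{A remark about Donaldson's construction of symplectic submanifolds}, J. Symplectic Geom. \textbf{1} (2002).

\bibitem[AMP]{AMP} D.~Auroux, V.~Mu\~noz and F.~Presas, \emph{Lagrangian submanifolds and Lefschetz pencils}, J. Symplectic Geom. \textbf{3} (2005).

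\bibitem[BCHH]{BCHH} J.~Breen, A.~Christian, K.~Honda and Y.~Huang, \emph{Convex hypersurface theory in contact topology}, arXiv:1907.06025.

\bibitem[BHH]{BHH} J.~Breen, K.~Honda and Y.~Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem[Ci]{Ci} K.~Cieliebak, \emph{A note on gradient-like vector fields}, preprint, 2024.

\bibitem[CE]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.

\bibitem[Do]{Do} S.~K.~Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44} (1996).

\bibitem[EL]{EL} P.~Erd\H{o}s and L.~Lov\'asz, \emph{Problems and results on $3$-chromatic hypergraphs and some related questions}, in: Infinite and finite sets, North-Holland, 1975.

\bibitem[Gi02]{Gi02} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM (Beijing, 2002), Vol.~II, 405--414.

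\bibitem[Gi17]{Gi17} E.~Giroux, \emph{Remarks on Donaldson's symplectic submanifolds}, arXiv:1803.05929.

\bibitem[GP]{GP} E.~Giroux and J.~Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. \textbf{21} (2017).

\bibitem[HW]{HW} A.~Hatcher and J.~Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque \textbf{6} (1973).

\bibitem[IMP]{IMP} A.~Ibort, D.~Mart\'inez-Torres and F.~Presas, \emph{On the construction of contact submanifolds with prescribed topology}, J. Differential Geom. \textbf{56} (2000).

\bibitem[LV]{LV} J.~Licata and V.~V\'ertesi, \emph{The Giroux correspondence in dimension 3}, 2024.

\bibitem[Mo]{Mo} J.-P.~Mohsen, \emph{Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces}, Ann. Fac. Sci. Toulouse Math. \textbf{28} (2019).

\bibitem[MM]{MM} J.~M.~Montesinos-Amilibia and H.~R.~Morton, \emph{Fibred links from closed braids}, Proc. London Math. Soc. \textbf{62} (1991).

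\bibitem[OS]{OS} S.~Yu.~Orevkov and V.~V.~Shevchishin, \emph{Markov theorem for transversal links}, J. Knot Theory Ramifications \textbf{12} (2003); arXiv:math/0112207.

\bibitem[Pr]{Pr} F.~Presas, \emph{Lefschetz type pencils on contact manifolds}, Asian J. Math. \textbf{6} (2002); arXiv:math/0007034.

\bibitem[Se]{Se} P.~Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology \textbf{42} (2003).

\bibitem[vK]{vK} O.~van Koert, \emph{Lecture notes on stabilization of contact open books}, M\"unster J. Math. \textbf{10} (2017), 425--455.

\end{thebibliography}

\end{document}
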